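\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linktoc=page]{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Ra}{\mathbb{R}_{\mathrm{alg}}}
\newcommand{\Sm}{\mathbb{S}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Cc}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{lemmadefinition}[theorem]{Lemma-Definition}
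\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Algebraic isotopy classes of knots and links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, over the field of real algebraic numbers, two closed embeddings of a union of circles into affine $3$-space are algebraically isotopic if and only if their real points form isotopic links. Classical link types are therefore exactly the $\A^1$-connected components of an algebro-geometric space of embeddings. We obtain the same classification for embeddings of the affine line, up to isotopies which fix a coordinate, and we show that over $\Qb$ every embedded line is isotopic in this sense to a straight line. The proofs rest on a calculus of complex crossing changes and on the vanishing of $K_2(\Qb)$.
\end{abstract}

\maketitle

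\tableofcontents

\section{Introduction}

In 1992, Shastri showed that every knot type is realized by a polynomial embedding $\A^1 \to \A^3$ (see \cite{shastri}). Several parts of knot theory have since been carried over to algebraic geometry by means of motivic homotopy theory. Lemari\'e-{}-Rieusset \cite{lr} asked for an algebro-geometric counterpart to knot theory and constructed a linking number with values in the Witt group. Agostini and Kummer \cite{ak} defined an arithmetic writhe and a notion of algebraic isotopy, and classified rational curves of degree at most four in $\mathbb{P}^3$. Wendt and Wittich \cite{ww} defined a motivic Alexander module, which vanishes for all complex embedded lines by a theorem of Frolov and Dorofeev \cite{fd}. The goal of this paper is to determine the isotopy classes themselves, for circles and lines in $\A^3$ and in all degrees. We find that over the field $\Ra$ of real algebraic numbers the algebraic theory coincides with the classical one.

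Let $C$ be a smooth affine curve over a field $k$. An \emph{algebraic isotopy} is a closed embedding $C \times \A^1 \to \A^3 \times \A^1$ over $\A^1$; it joins its fibres at $0$ and $1$. Two embeddings are \emph{algebraically isotopic} if a chain of such isotopies joins them. This is the affine version of the definition in \cite{ak}. Our model of the circle is $\Sm = \Spec(k[X,Y]/(X^2+Y^2-1))$, rather than the punctured plane used in \cite{lr}.

\begin{theorem}[Links]\label{main}
Let $k = \Ra$ and let $C$ be the disjoint union of $n \geq 1$ copies of $\Sm$. Taking real points induces a bijection from the set of algebraic isotopy classes of closed embeddings $C \to \A^3_k$ to the set of smooth isotopy classes of ordered oriented links with $n$ components in $\R^3$.
\end{theorem}

Surjectivity is classical (see \cite{kauffman}), and so is the approximation of a smooth isotopy by a family of polynomial maps over the real interval $[0,1]$ (see \cite{mr} for lines). An algebraic isotopy is much harder to come by, since it has to embed the complex curve for every complex value of the parameter. Among maps of a given degree, those which are not embeddings form a hypersurface, and the family has to miss it.

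Let us illustrate this on the union $H_c$ of the circles $(X,Y,0)$ and $(c+X,0,Y)$, which is embedded when $c \notin \{0,\pm 2\}$. It is a Hopf link for $0<|c|<2$ and a trivial link for $|c|>2$. Every nonconstant polynomial $c(s)$ takes the forbidden values. Nevertheless, by Theorem \ref{main}, $H_1$ is algebraically isotopic to $H_{1/2}$, and $H_3$ to $H_{-3}$.

Let $\Emb(C,\A^3)$ be the sheaf which sends a smooth $k$-scheme $U$ to the set of closed embeddings $C \times U \to \A^3 \times U$ over $U$.

\begin{corollary}\label{pizero}
With $k$ and $C$ as in Theorem \ref{main}, $\pi_0^{\A^1}(\Emb(C,\A^3))(k)$ is the set of types of ordered oriented links with $n$ components.
\end{corollary}

For $C = \A^1$ a condition at infinity is needed, as in topology: if $K(0)=0$, then $K(st)/s$ is an algebraic isotopy which pulls $K$ onto its tangent line. We call an isotopy \emph{level} if some linear combination of the three coordinates is independent of the parameter and nonconstant on each component of $C$. This plays the role of the monicity condition in Cazanave's homotopies of rational functions \cite{cazanave}. The linear combination may change from one isotopy of a chain to the next.

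\begin{theorem}[Lines]\label{lines}
\leavevmode
\begin{enumerate}
\item Over $\Ra$, taking real points induces a bijection from the set of level isotopy classes of closed embeddings $\A^1 \to \A^3$ to the set of oriented knot types.
\item Over $\Qb$, every closed embedding $\A^1 \to \A^3$ is level isotopic to $t \mapsto (t,0,0)$.
\end{enumerate}
\end{theorem}

Part (2) applies to all of Abhyankar's curves $(t^m,t^n,t^l+t)$ which are embeddings, and to all the examples left open in \cite{fd}. No invariant which is constant along level isotopies can show that one of them is non-rectifiable. We do not prove that they are rectifiable, since we do not extend isotopies to automorphisms of $\A^3$. Nor do we prove anything for transcendental coefficients. The arithmetic input is the equality $K_2(\Qb)=0$, which holds because this group is torsion \cite{garland} and uniquely divisible \cite{bt}, whereas $K_2(\C) \neq 0$.

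As in \cite{shastri} and \cite{fd}, we describe an embedding by a nodal plane projection and by the differences of heights at the nodes. Topology only sees the signs of these differences at the real crossings, and the problem is to remove everything else. In Section \ref{secmoves} we record changes of heights at non-real points by zero-cycles on $\Sym^2 C$ with coefficients in $\Qb^*$, and we construct isotopies when these cycles cancel and one coordinate stays fixed (see Theorem \ref{fixed}). In Section \ref{secaction} we let the coordinate vary and obtain an action of the group of cycles whose orbits are the link types (see Theorem \ref{action}). In Section \ref{secundo} we show by reciprocity laws that this action is trivial. This scheme is modelled on the computation of $SK_1$ by Mennicke symbols \cite{bms}. In the opposite direction, Fedorov \cite{fedorov} uses a higher Chow class to distinguish embeddings of non-rational complex curves up to automorphisms.

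Appendix \ref{applocal} contains the local computation in which $K_2$ enters. Appendix \ref{appreal} turns smooth isotopies into crossing changes and disposes of the solitary nodes which appear in Viro's encomplexed writhe \cite{viro}.

\section{Algebraic links and their moves}\label{secmoves}

In this section, we define moves and their cycles, and we construct the isotopies used in the rest of the paper.

\subsection{Conventions and notations}

The field $k$ is $\Ra$ or $\Qb \subset \C$. The curve $C = \Spec(B)$ is $\A^1_k$ or, if $k=\Ra$, a disjoint union of circles $C_1,\dots,C_n$. On a circle we put $\tau = X+iY$. Complex conjugation of points is denoted by $a \mapsto \bar a$, so that $|\tau(\bar a)| = |\tau(a)|^{-1}$. When $k=\Qb$, we agree that no point is real and that all conditions about conjugation, signs and real types are void. A \emph{general} choice is one made outside a nowhere dense semialgebraic set of parameters, among polynomials of sufficiently large degree.

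A function $x \in B$ is \emph{finite} if it is nonconstant on each component; it is then a finite morphism. A value of $x$ is \emph{ordinary} if it is neither real nor critical. A \emph{link} is a triple $K=(x,y,z)$ which generates the $k$-algebra $B$. Its \emph{real type} is the type of its real locus, closed up in the $3$-sphere if $C=\A^1$. Level isotopies preserve the real type, since on real points they extend to ambient isotopies preserving the levels of the fixed coordinate.

A \emph{chord} is a point $p=\{a,b\}$ of $\Sym^2 C$. For $f \in B$, we denote by $\delta f(p)$ the class of $f|_p$ modulo constants. Up to a factor independent of $f$, this is $f(a)-f(b)$, or the derivative of $f$ if $a=b$. Thus $\delta f$ is a section of a line bundle, and we denote its zero scheme by $D_f$. A triple is a link if and only if $D_x \cap D_y \cap D_z = \emptyset$.

The points of $D_x \cap D_y$ are the \emph{double chords} of the projection $(x,y)$, and $\Sing(x,y) \subset C(\Qb)$ is the set of their endpoints. The projection is \emph{birational} if this set is finite. In that case $B/k[x,y]$ has finite length and is the sum of its localizations at the singular points of the image. A singular point is an \emph{ordinary multiple point} if its branches are smooth with distinct tangents. A real node is either a \emph{real crossing} or, if its branches are conjugate, a \emph{solitary node}.

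\subsection{Definitions of moves and cycles}

\begin{definition}[Cycles]
A chord is \emph{imaginary} if it consists of two distinct points and is disjoint from its conjugate. A \emph{cycle} is a finitely supported function from imaginary chords to $\Qb^*$ which commutes with conjugation. Cycles form a group $\Ac$, written additively. We denote by $(p,\lambda)$ the cycle with values $\lambda$ at $p$, $\bar\lambda$ at $\bar p$ and $1$ elsewhere.
\end{definition}

\begin{definition}[Shears and moves]
Let $(x,y,z)$ and $(x,y,z')$ be links. The passage from the first to the second is a \emph{shear} if $z'-z \in k[x,y]$. It is a \emph{move} if it is a shear, or if $(x,y)$ is birational and the class of $z'-z$ in $B/k[x,y]$ is supported at non-real ordinary multiple points, called its \emph{exceptional points}. The \emph{cycle} of the move is the function $\delta z'/\delta z$ on the double chords of $(x,y)$. We use the same words when $x$ or $y$ is replaced.
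\end{definition}

Shears have cycle zero, elements of $\SL_3(k)$ are composites of shears, and moves preserve the real type. The linear interpolation of a shear is a level isotopy. (The only exception is the translation of a straight line along itself, which is a composite of three level ones.)

\begin{definition}[Simple cycles]
A cycle $\alpha$ is \emph{simple} if it arises as follows. Take finitely many disjoint finite subsets of $C(\Qb)$, called \emph{clusters}, which conjugation permutes without fixing any. Take equivariant functions $h,h'$ on their union, injective on each cluster. Then $\alpha = \delta h'/\delta h$ on the chords contained in a cluster, and $\alpha=1$ elsewhere.
\end{definition}

We discard the clusters on which $h'-h$ is constant. The remaining ones are the connected components of the graph formed by the support of $\alpha$, and we denote their union by $|\alpha|$. We say that $\alpha$ \emph{avoids} a set if $|\alpha|$ is disjoint from it. The cycles $(p,\lambda)$ and the cycles of moves are simple.

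\subsection{Moves which fix a coordinate}

Let $x$ be a finite coordinate. An \emph{$x$-move} is a move of one of the two other coordinates whose exceptional points lie over ordinary values of $x$.

For a ring $R$, let $W(R)$ be the free product of two copies of the additive group $R[U]$. We call its elements \emph{words}. A letter $T$ from the first copy acts on $R^2$ by the \emph{horizontal} shear $(y,z) \mapsto (y+T(z),z)$, and a letter from the second by the \emph{vertical} shear $(y,z) \mapsto (y,z+T(y))$.

\begin{theorem}\label{fixed}
If $K$ and $K'$ are joined by a sequence of $x$-moves whose cycles add up to zero, then they are joined by an algebraic isotopy in which $x$ is fixed.
\end{theorem}

\begin{proof}
There is a finite set $\Sigma$ of closed points of $\Spec(k[x])$, all ordinary, such that each move is given by a letter with coefficients in the ring $R \subset k(x)$ of functions regular outside $\Sigma$. Hence $K'=wK$ with $w \in W(R)$.

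Let $\nu \in \Sigma$. The completion of $k[x]$ at $\nu$ is $O = \Qb[[\pi]]$, and $B \otimes_{k[x]} O = O^d$. Each link of the sequence thus gives $d$ points of $O^2$ with distinct reductions. Some word $u \in W(O)$ takes the points of $K$ to those of $K'$: by linear shears, make both coordinates injective modulo $\pi$, and then use Lagrange interpolation twice.

We apply Theorem \ref{local} to the loop $u^{-1}w$. The letters of $u$ have weight $1$. The weight of a move at a pair of points is the value of its cycle, because branches through an exceptional point are transverse. So there is a word $\ell(s)$ over $\Lambda = \Qb[s]((\pi))$ which fixes the points of $K$, with $\ell(0)=1$ and $\ell(1)=u^{-1}w$. Let $u(s)$ and $w(s)$ be obtained by multiplying all letters by $s$, and put
\[ e_\nu(s) = u(s)\,\ell(s)\,w(s)^{-1} \in W(\Lambda). \]
This word is trivial at $s=0$ and at $s=1$, and $e_\nu(s)w(s)K = u(s)K$.

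Write $e_\nu$ as a finite sequence of letters. The cancellations which make it trivial at $s=j$ are linear conditions with rational coefficients on this sequence; let $V_j$ be the subspace which they define. The sequence has the form $(1-s)a_0+sa_1+s(s-1)a_2$ with $a_0 \in V_0$ and $a_1 \in V_1$. By the Chinese remainder theorem, we can approximate $a_0,a_1$ over $R$, within these subspaces, and $a_2$ over $R[s]$, by sequences which are also close to zero at the other points of $\Sigma$. The product over $\nu$ of the resulting words is a word $e(s) \in W(R[s])$ with $e(0)=e(1)=1$.

The triple $K_s = e(s)w(s)K$ equals $K$ at $s=0$ and $K'$ at $s=1$. Outside $\Sigma$ it is the image of $K$ by an automorphism. If the approximations are close enough, then at each $\nu \in \Sigma$ it is integral and congruent modulo $\pi$ to $u(s)K$. It therefore lies in $B[s]^3$, and by Nakayama's lemma it generates the finite $k[x,s]$-algebra $B[s]$.
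\end{proof}

\section{The action of cycles on links}\label{secaction}

In this section, we show that the effect of a move depends only on its cycle, whichever projection is used to perform it.

\subsection{Modifying a link by a simple cycle}

Let $\alpha$ be a simple cycle, given by functions $h,h'$. A finite function is \emph{adapted} to $\alpha$ if each cluster lies in one of its ordinary fibres. It is \emph{separating} if it is injective and unramified on $|\alpha|$. A \emph{presentation} of $\alpha$ is a link $(\xi,\eta,\zeta)$ such that $(\xi,\eta)$ is birational, each cluster is the full preimage of a non-real ordinary multiple point, and $\zeta-h$ is constant on each cluster. By the Chinese remainder theorem, a presentation admits a move of $\zeta$ with cycle $\alpha$ and with these exceptional points.

We use two general position facts about a link $(x,y,z)$ with $z$ separating.
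\begin{enumerate}
\item[(G1)] If $(x,z)$ is an immersion, then $x+P(z)$ is adapted when $P$ is general among the polynomials which make it constant on each cluster.
\item[(G2)] If $x$ is adapted and $z-h$ is constant on each cluster, then $(x,y+Q(z),z)$ is a presentation when $Q$ is general among the polynomials which make $y+Q(z)$ constant on each cluster.
\end{enumerate}
Both follow by counting conditions. The values and derivatives of a polynomial at distinct values of $z$ can be varied independently, and the chords killed by $z$ are not killed by $(x,y)$.

Suppose that the first coordinate $x$ of a link is adapted. By shears which fix $x$, we can make $y$ separating, then replace $z$ by a separating function $z+R(y)$ which differs from $h$ by a constant on each cluster, and then apply (G2). So there is a sequence of $x$-moves with total cycle $\alpha$. By Theorem \ref{fixed}, the level isotopy class of its end does not depend on the sequence. We call it the class \emph{computed with $x$}.

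\begin{lemmadefinition}\label{dot}
Every link $K$ can be transformed by shears into a link with a coordinate adapted to $\alpha$. The class computed with this coordinate depends only on $K$ and $\alpha$. We denote it by $K \cdot \alpha$.
\end{lemmadefinition}

\begin{proof}
Call a projection \emph{good} if it is an immersion and is injective on $|\alpha|$.

\textbf{First step:} If $(y,z)$ is good, then there are adapted functions in $x+k[y,z]$, and they all compute the same class.

After a linear change of $(y,z)$, the function $y$ is separating, and existence follows from (G1). Let $\xi,\xi'$ be two such functions. Choose $\zeta=z+R(y)$ as above. By (G1) and (G2), there is an adapted $\eta = y+Q(\zeta)$ such that $(\xi,\eta,\zeta)$ and $(\xi',\eta,\zeta)$ are presentations. Their moves compute the classes attached to $\xi$ and $\xi'$. They are also $\eta$-moves, and the two presentations differ by a shear which fixes $\eta$. Theorem \ref{fixed} applies.

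We thus have a class $\Phi_V$ for each plane $V$ of linear forms on $\A^3$ which gives a good projection of $K$.

\textbf{Second step:} $\Phi_V$ does not depend on $V$.

Any two good planes are joined by a chain of good planes in which consecutive ones share a separating form. So let $V=\langle y,z\rangle$ and $V'=\langle x,z\rangle$ with $z$ separating. Adding general multiples of $z$ to $x$ and $y$, we may assume that they are separating and that $(x,y)$ is an immersion. Choose a general $\zeta = z+R(y)$ as above, so that $(x,\zeta)$ and $(y,\zeta)$ are good. There is a presentation $(x+P(\zeta),y+Q(\zeta),\zeta)$ whose first two coordinates are adapted. The first of them computes $\Phi_V$, hence so does the second. By the first step applied to $(x,\zeta)$, we may use instead an adapted function $\eta = y+Q'(x)$. The links $(x,\eta,\zeta)$ and $(x,\eta,z)$ differ by a shear which fixes $\eta$, and on the latter $\eta$ computes $\Phi_{V'}$.

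\textbf{Third step:} The class $\Phi=\Phi_V$ is unchanged by shears.

It is invariant under $\SL_3(k)$ and under translations. Every polynomial in $x,y$ is a sum of polynomials in general linear forms in $x,y$. It therefore suffices to treat $z \mapsto z+P(y)$ with $y$ finite. For general $c$, the projection $(y,z+cx)$ is good before and after this shear, and the algebra which it generates does not change. The first step applies.

Finally, if $x$ is adapted, then it computes $\Phi$, because $(y+cx,z+c'x)$ is good for general $c,c'$.
\end{proof}

\begin{lemma}\label{assoc}
Let $K=(x,y,z) \to K'=(x,y,z')$ be a move with cycle $\alpha$ and with $(x,y)$ birational. If $\beta$ is simple and avoids $\Sing(x,y)$, then $K' \cdot \beta = K \cdot (\alpha+\beta)$.
\end{lemma}

\begin{proof}
After a general linear change of $(x,y)$, the function $y$ takes distinct values at the singular points of the projection and at the points of $|\beta|$. As in (G1), there is a function $\xi=x+P(y)$ which is adapted to $\beta$ and takes ordinary values at the exceptional points. The move is then a $\xi$-move, and both sides can be computed with $\xi$.
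\end{proof}

\subsection{Construction of the action}

\begin{lemma}[Moving lemma]\label{moving}
Let $K$ and $L$ have the same real type and let $\Sigma \subset C(\Qb)$ be finite. There are a simple cycle $\gamma$ and a finite set $\Sigma' \supset |\gamma|$ disjoint from $\Sigma$ such that $L \cdot \beta = K \cdot (\gamma+\beta)$ for every simple $\beta$ which avoids $\Sigma'$.
\end{lemma}

\begin{proof}
By Lemma \ref{assoc}, it suffices to join $K$ to $L$ by shears and by moves whose sets $\Sing$ are finite, pairwise disjoint and disjoint from $\Sigma$. By Theorem \ref{topology}, and by enlarging $\Sigma$ at each stage, we may assume that $K=(x,y,z)$ and $L=(x,y,z')$, where $(x,y)$ is nodal and $\delta z'/\delta z>0$ at the real nodes.

After a general linear change of $(x,y)$, the nodes lie in distinct fibres of $x$. Adding a general multiple of $y$ to $z$, we may assume that $\Sing(x,z)$ is finite and disjoint from $\Sigma$. Choose $\tilde y = y+cz$ such that $\Sing(x,\tilde y)$ is finite and misses the fibres through the nodes. Now choose a polynomial $g(x)$, positive on $\R$, such that:
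\begin{itemize}
\item $g=\delta z'/\delta z$ at the nodes of $(x,y)$;
\item $g-1$ vanishes to high order on $\Sing(x,\tilde y)$;
\item the zeros of $g$ are simple and ordinary, and their fibres miss $\Sigma \cup \Sing(x,z)$.
\end{itemize}
In the sequence
\[ (x,y,z) \to (x,\tilde y,z) \to (x,\tilde y,gz) \to (x,y,gz) \to (x,y,z') \]
all the steps but the third are shears. The third is a move, whose exceptional points are the images of the fibres over the zeros of $g$. The set $\Sing(x,gz)$ is disjoint from $\Sigma$.
\end{proof}

Write $K \approx L$ if $K \cdot \beta = L \cdot \beta$ for all simple $\beta$ which avoid some finite set. Taking $\beta=0$ shows that $K$ and $L$ are then level isotopic. Let $\Ec$ be the set of links modulo $\approx$.

\begin{theorem}\label{action}
The group $\Ac$ acts on $\Ec$ in such a way that a move with cycle $\alpha$ takes the class of $K$ to $K\alpha$. Two links lie in the same orbit if and only if they have the same real type.
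\end{theorem}

\begin{proof}
Let $\alpha$ be simple and let $K_1$ be obtained from $K$ by shears and by one move with cycle $\alpha$. By Lemma \ref{assoc}, $K_1 \cdot \beta = K \cdot (\alpha+\beta)$ for all $\beta$ which avoid a finite set $\Sigma_1 \supset |\alpha|$. So the class $K\alpha \in \Ec$ of $K_1$ depends only on $K$ and $\alpha$.

Suppose that $K \approx L$, with finite set $\Sigma_0$. Apply Lemma \ref{moving} to $K,L,\Sigma_1$ to get $\gamma$ and $\Sigma'$. Apply it again to $K,K_1,\Sigma_0 \cup \Sigma'$ to get $\gamma_1$. If $\beta$ avoids all the sets involved, then
\begin{align*}
L \cdot (\alpha+\beta) &= K \cdot (\gamma+\alpha+\beta) = K_1 \cdot (\gamma+\beta) = K \cdot (\gamma_1+\gamma+\beta) \\
&= L \cdot (\gamma_1+\beta) = K \cdot (\gamma_1+\beta) = K_1 \cdot \beta.
\end{align*}
Thus $L\alpha=K\alpha$, and each simple cycle defines a map $\Ec \to \Ec$.

The maps defined by disjoint simple cycles commute, since both composites are defined by their sum. Let $\alpha,\alpha'$ be arbitrary simple cycles. By Lemma \ref{moving}, we can write $K\alpha=K\gamma$ with $\gamma$ disjoint from $\alpha'$, and $K\alpha'=K\gamma'$ with $\gamma'$ disjoint from $\alpha$ and $\gamma$. Then
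\[ K\alpha\alpha' = K\gamma\alpha' = K\alpha'\gamma = K\gamma'\gamma = K\gamma\gamma' = K\alpha\gamma' = K\gamma'\alpha = K\alpha'\alpha. \]

Finally, let $\alpha_1,\dots,\alpha_r$ be simple cycles supported in one cluster and its conjugate, and assume that their sum $\alpha$ is simple. If $\beta$ avoids these two clusters, then $K\alpha_1\cdots\alpha_r\beta$ and $K\alpha\beta$ can be computed with a single coordinate adapted to all these cycles. They are isotopic by Theorem \ref{fixed}, so $K\alpha_1\cdots\alpha_r=K\alpha$. It follows that the maps $(p,\lambda)$ define an action of $\Ac$, and that every simple cycle acts as the sum of its terms. The description of the orbits follows from Lemma \ref{moving}.
\end{proof}

\section{How to undo a complex crossing change}\label{secundo}

In this section, we prove the following statement and deduce the results of the introduction.

\begin{theorem}\label{trivial}
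The action of $\Ac$ on $\Ec$ is trivial.
\end{theorem}

If $k=\Qb$, there is only one orbit, so it suffices to find for each $(p,\lambda)$ one class which it fixes. Let $p=\{a,b\}$, $y=(t-a)(t-b)$ and $x=ty$. The first step of the loop
\[ (x,y,t) \to (x,y,\lambda t) \to (x,t,\lambda t) \to (x,t,t) \to (x,y,t) \]
is a move with cycle $(p,\lambda)$, and the other steps are shears. This proves the theorem in this case. Until Subsection \ref{subend} we assume that $k=\Ra$; we now need relations which hold in every orbit.

\subsection{A reciprocity law}

Let $w$ be finite. We call $x$ \emph{$w$-plain} if $(x,w)$ is birational and all its singular points are non-real ordinary multiple points.

Let $x_0,x_1,z_0,z_1$ be $w$-plain and such that the four triples $(x_i,w,z_j)$ are links. Consider the rational functions $\phi=\delta x_1/\delta x_0$ and $\psi=\delta z_1/\delta z_0$ on $D_w$. The steps of the loop
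\[ (x_0,w,z_0) \to (x_1,w,z_0) \to (x_1,w,z_1) \to (x_0,w,z_1) \to (x_0,w,z_0) \]
are moves, and their cycles add up to the tame symbol $\partial\{\phi,\psi\} : p \mapsto (\psi^{v_p(\phi)}\phi^{-v_p(\psi)})(p)$.

\begin{proposition}\label{reciprocity}
If $\phi$ and $\psi$ are positive on $D_w(\R)$, then $2\,\partial\{\phi,\psi\}$ acts trivially on all of $\Ec$.
\end{proposition}

\begin{proof}
Fix a real type $T$.

\textbf{First step: localization.} Interpolate linearly to get $x_s$ and $z_r$, for $s,r \in [0,1]$. By positivity, $(x_s,w)$ and $(z_r,w)$ have no real double chord. By Bertini's theorem, the hypotheses hold for each rectangle of a general grid in $[0,1]^2$. The symbol is additive in the rectangle. By compactness, it suffices to treat those rectangles which lie in a small neighbourhood of a given point $(s,r)$.

\textbf{Second step: a model of type $T$.} The symbol does not change if we add the same polynomial $P(w)$ to all the $x_s$ and the same $Q(w)$ to all the $z_r$. Choose a real arc on each component, such that $w$ maps these arcs diffeomorphically onto disjoint intervals. On these arcs, $(x_s,z_r)$ can be made to approximate any smooth map. For circles, we make it trace a diagram of $T$, each arc closing up at a transverse self-crossing. For the line, we make it trace a diagram of a long knot of type $T$. We take $P,Q$ general, and of degrees so large that the leading terms do not depend on $s,r$.

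The real plane curve $(x_s,z_r)$ is then immersed, with finitely many transverse double points. Changing some of the crossings of $(x_s,w,z_r)$ produces a link of type $T$. Indeed, for circles we may stack the remaining loops above the diagram and make each of them descending; for the line we make the two tails monotone, one below and one above. Call the crossings to be changed \emph{marked}. The function $w$ embeds all but finitely many fibres of $x_s$ and of $z_r$. So, for general $P,Q$, a marked crossing is the only double chord of the complex projection in its fibre of $x_s$, and likewise in its fibre of $z_r$.

For a nearby link $(x,w,z)$, let $K(x,z)=(x,y,z)$, where the class of $y$ in $B/k[x,z]$ is that of $-w$ at the marked crossings and that of $w$ at all other singular points. This link is well defined up to shears, and it has type $T$.

\textbf{Third step: one side of a rectangle.} Let $(x,w,z) \to (x,w,z')$ be a side, with cycle $\alpha$. We claim that
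\begin{equation}\label{side}
K(x,z') = K(x,z)(\alpha+e) \quad\text{in } \Ec,
\end{equation}
where $2e$ acts trivially on the orbit of type $T$.

Before choosing the rectangle, surround the $x$-coordinates of the marked crossings by two systems of short intervals, with disjoint sets of endpoints $F_1,F_2 \subset k$. We take these endpoints general, so that $w$ embeds their fibres. Let $d$ be the degree of $x$. Choose a polynomial $\theta$ congruent to $0$ on $F_1$ and to $1$ on $F_2$, to order $3d$. Put $z''=z+\theta(x)(z'-z)$. After a small perturbation of $\theta$, the triple $(x,w,z'')$ is a link. If the rectangle is small, then the only singular points of $(x,z'')$ over the closed intervals are the displaced marked crossings. Passing through $K(x,z'')$, we may therefore assume that $z'-z$ is divisible by $\prod_{c \in F}(x-c)^{3d}$, where $F$ is $F_1$ or $F_2$.

Choose three polynomials $g_1,g_2,g_3$ in $x$ with simple zeros. We require that their real zeros are exactly the points of $F$ and that their other zeros are general. We also require that they are congruent, to high order, to $-1$ at the marked crossings of $(x,z)$ and $(x,z')$, and to $1$ at the other singular points of these two projections. Let $g$ be one of $g_1,g_2,g_3,g_1g_2g_3$. Up to shears,
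\[ K(x,z)=(x,gw,z) \quad\text{and}\quad K(x,z')=(x,gw,z'). \]
Locally over a point of $F$ we have $B=k[x][w]$, hence $g^{d-1}B \subset k[x,gw]$, and so $z'-z \in k[x,gw]$ there. The passage from the first link to the second is therefore a move. Its cycle is $\alpha+e(g)$, where $e(g)$ is the function $\delta z'/\delta z$ on the chords of the fibres over the non-real zeros of $g$.

By Theorem \ref{action}, the four cycles $e(g_1)$, $e(g_2)$, $e(g_3)$ and $e(g_1g_2g_3)$ act in the same way on the orbit. The last is the sum of the first three, so $2e(g_1)$ acts trivially. This proves \eqref{side}.

The same argument applies with $x$ and $z$ exchanged. Going around the rectangle, we find that twice its symbol fixes $K(x,z)$, and hence its whole orbit.
\end{proof}

Let $\chi(p,\lambda)$ be the class of $2(p,\lambda)$ in the quotient of $\Ac$ by the kernel of the action. Since $\Qb^*$ is divisible, it suffices to prove that $\chi=0$. For the same reason, a homomorphism on $\Qb^*$ or on $k_{>0}$ vanishes as soon as a nonzero multiple of it does. Note also that $(\Qb^*)^m$ has no proper open subgroup.

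For a non-real point $a$ of the line or of the circle, we denote by $q_a$ a function of degree $2$ which vanishes at $a$ and $\bar a$ and is positive on the real locus.

\begin{lemma}\label{geodesic}
Let $U$ be the set of non-real points of the line, or the set of points of the circle at which $X$ is not real, with a finite conjugation-stable set removed. Let $F(a,\cdot)$, for $a \in U$, be homomorphisms from $\Qb^*$ to an abelian group which vanish on $k_{>0}$. If $F(a,q_b(a))=F(b,q_a(b))$ for each $a$ and all but finitely many $b$, then $F=0$.
\end{lemma}

\begin{proof}
It suffices to find a real arc of points $b$ along which $q_a(b)$ is purely imaginary while the argument of $q_b(a)$ varies. Indeed, $4F(a,\cdot)$ then has open kernel.

On the line, let $c \in k$ vary, write $a=c+\rho e^{i\vartheta}$ and take $b=c+i\rho$. For monic $q_a,q_b$ we find $q_a(b)=-2i\rho^2\cos\vartheta$ and $q_b(a)=2\rho^2 e^{i\vartheta}\cos\vartheta$.

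On the circle, $q_a$ is the equation of a real line which misses the real circle. Let the point $r$ vary on this line, and let $q_b=0$ be the line through $r$ perpendicular to the radius. Then $r$ is the midpoint of $b$ and $\bar b$, so $q_a(b)$ is purely imaginary. In an affine coordinate on the line $q_a=0$, the number $q_b(a)$ is a real multiple of $a-r$.
\end{proof}

\subsection{Chords between two components}

\begin{proposition}\label{cross}
If $a$ and $b$ are non-real points of different circles, then $\chi(\{a,b\},\cdot)=0$.
\end{proposition}

\begin{proof}
We may assume that $a \in C_1$ and $b \in C_2$.

\textbf{First step: sums over fibres.} Call a function on a circle \emph{triangular} if, in suitably rotated coordinates, it equals $A(X+P(Y))+A'$ with $A \neq 0$. Together with $Y$, it embeds the circle in the plane. We claim that
\[ \kappa = \sum_{b \in Z} \chi(\{a,b\},\mu) \]
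is the same for all ordinary fibres $Z$ of all triangular functions on $C_2$.

Let $w$ be triangular on each component and affine in $X$ on $C_1$, and assume that the real components have disjoint images under $w$. Consider functions $f$, positive on the real locus, of the following kind. On each $C_j$ with $j \geq 2$, $f$ is a general affine function of $Y$. On $C_1$, it is either a function $q_c$ with $w(c)$ ordinary, or a general product of three such functions close to $(\sqrt2-Y)(\sqrt2+Y)(2+Y)$. The odd part in $Y$ of this last function is $Y(1+X^2)$, so $f$ is $w$-plain in both cases.

Let $N(w)$ be the monic polynomial with simple zeros at the values of $w$ on the zeros of $f$. The functions $Nf$ and $-N/f$ lie in $B$ and are $w$-plain, and on a chord $\{c,c'\} \in D_w$ we have
\[ \delta(Nf)/\delta(-N/f) = f(c)f(c'). \]
Proposition \ref{reciprocity} thus applies to $\{f(c)f(c'),g(c)g(c')\}$, for any two such functions $f,g$ whose zeros lie in different fibres of $w$. By bimultiplicativity, we may replace $f$ and $g$ by products of quotients which are equal to $1$ outside $C_1$. In this way we obtain on $C_1$ all positive constants and all the squares $q_c^2$. For such $f$ and $g$, the symbol on the part of $D_w$ which joins $C_1$ to $C_2$ is the pullback of $\{f,g\}$. On the other parts it does not depend on $w|_{C_2}$.

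Let $\tilde w$ be a second function like $w$, differing from it only on $C_2$, and put for $c \in C_1$
\[ F(c,\mu)= \sum_{b \in C_2,\ w(b)=w(c)} \chi(\{c,b\},\mu) \ - \sum_{b \in C_2,\ \tilde w(b)=w(c)} \chi(\{c,b\},\mu). \]
Subtracting the relations for $w$ and $\tilde w$, we see that $4F$ satisfies the hypotheses of Lemma \ref{geodesic}. Hence $F=0$.

Now let two fibres $Z,\tilde Z$ be given. Choose $w|_{C_1}$ of degree $2$, general and close to $q_a$. Then $w(a)$ is non-real and close to $0$, whereas $w$ is bounded away from $0$ on $C_1(\R)$. Compose the two triangular functions with real affine maps so that they take the value $w(a)$ on $Z$ and on $\tilde Z$. Their real images are then close to $0$, so the disjointness condition can be met. The equality $F(a,\mu)=0$ is our claim.

\textbf{Second step: arguments.} The fibres of the functions of degree $2$ are the pairs $\{b,b'\}$ with $|\tau(b)\tau(b')|=1$, and for non-real $b$ they are ordinary unless $b'=\bar b$. It follows that $\chi(\{a,b\},\mu)$ depends on $b$ only through $|\tau(b)|$. For $c \neq 0$, the function $(X-c)^2=c^2+1-2cX-Y^2$ is triangular, and its general fibre is a union of two fibres of $X$. So $\kappa=2\kappa$, which gives $\kappa=0$ and
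\begin{equation}\label{flip}
\chi(\{a,\bar b\},\mu)=-\chi(\{a,b\},\mu).
\end{equation}
The same statements hold with $a$ and $b$ exchanged. Therefore
\[ \chi(\{a,b\},\mu)=\chi(\{\bar a,\bar b\},\mu)=\chi(\{a,b\},\bar\mu), \]
and $\chi(\{a,b\},\cdot)$ vanishes on the numbers of modulus $1$.

\textbf{Third step: moduli.} Let $\lambda>0$, and identify points with their coordinate $\tau$. By the second step, we may assume that $0<a \leq b<1$. Suppose first that $a<b$, and put
\[ R=\frac{a^{-1}-a}{b^{-1}-b}, \qquad c=a-Rb. \]
Then $|c|<R-1$. Choose radii $R_1=1$ and $R_2=R$, and widely spaced larger radii $R_3,\dots,R_n$. For $I \subset \{1,2\}$, put $w=R_jY$ on $C_j$, and put $x_I=R_jX+c$ if $j \in I$ and $x_I=R_jX$ otherwise. The real curve $(x_I,w)$ is a family of nested circles, and $(x_\emptyset,w)$ is an embedding, since concentric circles meet only at infinity.

Apply Proposition \ref{reciprocity} to $x_\emptyset,x_I$ and to $x_\emptyset,\lambda x_\emptyset$. It shows that $\sum\chi(p,\lambda)=0$, where $p$ runs through the nodes of $(x_I,w)$ up to conjugation. Add the relations for $I=\{1\}$ and $I=\{2\}$, and subtract the relation for $I=\{1,2\}$. Only the nodes between $C_1$ and $C_2$ remain, and they are $\{a,b\}$ and $\{-a,-b\}$. These contribute equally by the second step, so $\chi(\{a,b\},\lambda)=0$.

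If $a=b$, rotate $C_2$ so that $X(b)$ is not real. Consider the fibre through $b$ of the triangular function $(X-c)^2+\varepsilon Y$, with $c$ large and $\varepsilon$ small. Two of its points are near infinity. A third point $b'$ satisfies $\tau(b')=1/\tau(b)$ and $d\log\tau(b')/d\varepsilon = i/(X(b)-c)$ at $\varepsilon=0$, so that its modulus moves with $\varepsilon$. These three points come under the case already treated, and $\kappa=0$ gives the result for $b$.
\end{proof}

\subsection{Chords within a component}

Let $C_1$ be the line or one of the circles. On $C_1$, let $(u,v)$ be $((t-c)^2,t-c)$ with $c \in k$, or a rotation of $(X,Y)$. Every function of degree $2$ on $C_1$ is an affine function of such a $u$.

When we apply Proposition \ref{reciprocity} below, we give the functions only on $C_1$. On the other circles we take $w$, $x_0=x_1$ and $z_0$ general of degree $2$, in such a way that the real components have disjoint images under $w$. There, $z_1=z_0$ unless we say otherwise. The additional terms come from chords between different components, so they vanish by Proposition \ref{cross}.

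\begin{lemma}\label{parallel}
If the imaginary chord $p$ is a fibre of a real function of degree $2$ on $C_1$, then $\chi(p,\cdot)=0$.
\end{lemma}

\begin{proof}
Take $w=u$, so that $D_w \cap \Sym^2 C_1$ is the line with coordinate $u$. Take $x_0=z_0=v$, $x_1=q_a(u)v$, and $z_1=\lambda v$ with $\lambda>0$ or $z_1=q_b(u)v$. Proposition \ref{reciprocity} gives the hypotheses of Lemma \ref{geodesic}.
\end{proof}

\begin{proposition}\label{within}
For every imaginary chord $p_0$ of $C_1$, we have $\chi(p_0,\cdot)=0$.
\end{proposition}

\begin{proof}
Choose $u$ injective on $p_0 \cup \bar p_0$, and let $\sigma=\delta v/\delta u$ be the slope of a chord. Lemma \ref{parallel} covers the chords of real slope, so we may assume that $\sigma(p_0)$ is not real.

Let $w=v+P(u)$, where $P$ has large odd degree and positive leading coefficient, and is general subject to $\delta w(p_0)=0$. Then $(u,w)$ embeds $C_1$ and the value $\omega=w(p_0)$ is ordinary. No other chord of the fibre $Z=w^{-1}(\omega) \cap C_1$ has slope $\sigma(p_0)$ or $\overline{\sigma(p_0)}$. Indeed, the chords with these slopes form a curve. Lying in $Z$ imposes two conditions on $P$ for those disjoint from $p_0$, and one condition for the finitely many others.

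Put $x_\varepsilon=u-\varepsilon v$ with $\varepsilon \geq 0$ small. On $D_{x_\varepsilon}$ we have $\delta w=(1+\varepsilon\Delta)\delta v$, where $\Delta$ is the divided difference of $P$ at the two values of $u$. On a real chord of $D_{x_\varepsilon}$, these two values are either real, or conjugate with $|\im u| \leq \varepsilon(|u|+1)$. So $\Delta$ is bounded below uniformly in $\varepsilon$, and $(x_\varepsilon,w)$ has no real double chord. For general small $\varepsilon>0$, we may therefore apply Proposition \ref{reciprocity} to $x_0,x_\varepsilon$, with $z_0=u$ on $C_1$ and $z_1=(w-\omega)(w-\bar\omega)z_0$ on all of $C$. The double chords of $(x_\varepsilon,w)$ in $C_1$ contribute nothing, by Lemma \ref{parallel}. What remains is
\[ \sum_{p \subset Z} \chi(p,1-\varepsilon\sigma(p))=0. \]

Let $\sigma_0=\sigma(p_0),\sigma_1,\dots,\sigma_m$ be the non-real slopes which occur, up to conjugation. The logarithmic derivatives in $\varepsilon$ of the functions $1-\varepsilon\sigma_j$ and $1-\varepsilon\bar\sigma_j$ are linearly independent. By the implicit function theorem over the real closed field $k$, the tuples $(1-\varepsilon\sigma_j)_j$ generate an open subgroup of $(\Qb^*)^{m+1}$, hence the whole group. Some combination of the relations above is thus $\chi(p_0,\lambda)=0$.
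\end{proof}

Propositions \ref{cross} and \ref{within} complete the proof of Theorem \ref{trivial}.

\subsection{Proofs of the main results}\label{subend}

\begin{proof}[Proof of Theorems \ref{main} and \ref{lines}]
By Theorems \ref{action} and \ref{trivial}, two links of the same real type have the same class in $\Ec$, so they are level isotopic. Over $\Qb$ this applies to any two embedded lines. Conversely, level isotopies preserve the real type, and so do all algebraic isotopies when the real locus is compact. Every type occurs, by polynomial or trigonometric approximation \cite{shastri,kauffman} followed by a general perturbation with coefficients in $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pizero}]
The map from $\Emb(C,\A^3)(k)$ to $\pi_0^{\A^1}(\Emb(C,\A^3))(k)$ is surjective \cite[Section 2, Corollary 3.22]{mv}, and it identifies algebraically isotopic embeddings. On the other hand, the locally constant functions from $U(\R)$ to the set of link types form an $\A^1$-invariant Nisnevich sheaf in $U$. The real type is a morphism from $\Emb(C,\A^3)$ to this sheaf, so it factors through $\pi_0^{\A^1}$. We conclude by Theorem \ref{main}.
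\end{proof}

\appendix

\section{Loops of shears over a field of Laurent series}\label{applocal}

In this appendix, we prove the local statement used for Theorem \ref{fixed}. We put $E=\Qb((\pi))$, with valuation $v$ and valuation ring $O$, and $\Lambda=\Qb[s]((\pi))$. The tame symbol $\partial : K_2(E) \to \Qb^*$ is normalized by $\partial\{\pi,\lambda\}=\lambda$.

A \emph{configuration} is a $d$-tuple of distinct points $(y_i,z_i) \in E^2$. We write $y_{ij}=y_i-y_j$ and $z_{ij}=z_i-z_j$. A \emph{path} is a word in $W(E)$ which takes one given configuration to another. Two paths are \emph{homotopic} if they are the values at $s=0$ and $s=1$ of a word in $W(\Lambda)$ with the same source and target. Homotopy classes of paths form a groupoid.

A configuration is \emph{integral} if its points lie in $O^2$ and have distinct reductions. The \emph{weight} at $\{i,j\}$ of a vertical letter $(y,z) \to (y,z')$ between integral configurations is the reduction of $(z'_{ij}/z_{ij})^{v(y_{ij})}$, interpreted as $1$ if $y_{ij}$ is zero or a unit. The weight of a horizontal letter is defined by exchanging $y$ and $z$.

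\begin{theorem}\label{local}
Consider a loop all of whose intermediate configurations are integral. If for each pair $\{i,j\}$ the product of the weights of its letters is $1$, then the loop is null-homotopic.
\end{theorem}

A \emph{rectangle} is a loop of four letters $(y,z) \to (y',z) \to (y',z') \to (y,z') \to (y,z)$. We begin with words in linear letters acting on a single nonzero vector. The idea of reading Steinberg's relations as polynomial homotopies is standard (see \cite{jardine}).

\begin{lemma}\label{rankone}
At each vector of $E^2 \setminus \{0\}$ there is a homomorphism $T$ from $\Qb^*$ to the group of linear loops modulo linear homotopies. These homomorphisms commute with all linear paths, and the rectangle with opposite corners $(a,b),(a',b') \in (E^*)^2$ is $T(\partial\{a'/a,b'/b\})$.
\end{lemma}

\begin{proof}
The Steinberg group $\St_2(E)$ is the quotient of the group of linear words by the relations
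\[ w_{ij}(c)\,x_{ij}(a)\,w_{ij}(c)^{-1}=x_{ji}(-a/c^2), \quad\text{where } w_{ij}(c)=x_{ij}(c)x_{ji}(-1/c)x_{ij}(c). \]
Replacing $a$ by $sa$ shows that they hold up to homotopy. The kernel of $\St_2(E) \to \SL_2(E)$ is central, and it is an extension of $K_2(E)$ by the cube of the fundamental ideal of the Witt ring \cite{matsumoto,suslin}. That cube is zero for our field. We obtain a homomorphism from $K_2(E)$ to loops which commutes with all linear paths.

Let $h(a)=w_{12}(a)w_{12}(-1)$. The elements $g_1=x_{21}(b/a)h(a)$ and $g_2=x_{12}(a/b)w_{21}(b)$ both take $(1,0)$ to $(a,b)$. The first is compatible with vertical letters and the second with horizontal ones. Up to a null-homotopic factor $x_{12}(*)$, we have
\[ g_1^{-1}g_2=h(a)^{-1}h(a/b)h(1/b)^{-1}=\{a,b\}^{\pm1}, \]
with a fixed sign. Taking the alternating product over the four corners, and normalizing the sign, we see that the rectangle is the image of $\{a'/a,b'/b\}$.

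The kernel of $\partial$ is generated by $K_2(\Qb)=0$ and by the symbols $\{1+\pi c,b\}$ with $c \in O$. The corresponding rectangles are null-homotopic, because $1+s\pi c$ is a unit of $\Lambda$.
\end{proof}

Call a configuration \emph{primitive} if the $y_i$ are distinct and the $z_i$ are distinct. An \emph{edge} is a letter between primitive configurations. By Lagrange interpolation, two primitive configurations with the same $y$, or the same $z$, are joined by an edge. By linear interpolation, this edge is unique up to homotopy. Translations commute with all paths up to homotopy, as one sees by multiplying the translation by $s$.

Fix $i \neq j$ and a primitive configuration, and let only $y_i$ and $z_j$ vary. The horizontal letter and the vertical letter
\[ a(U-z_j)\prod_{l \neq i,j}\frac{U-z_l}{z_i-z_l}, \qquad a(U-y_i)\prod_{l \neq i,j}\frac{U-y_l}{y_j-y_l} \]
act on the vector $(y_{ij},z_{ij})$ as $x_{12}(a)$ and $x_{21}(a)$. They fix all the other coordinates, and their denominators do not vary. Linear words and their homotopies therefore lift. Lemma \ref{rankone} gives loops $T_{ij}(\lambda)$ at every primitive configuration, which commute with the edges changing only $y_i$ or only $z_j$. A rectangle in these two variables equals $T_{ij}(\partial\{y'_{ij}/y_{ij},z'_{ij}/z_{ij}\})$.

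\begin{lemma}\label{central}
The loops $T_{ij}(\lambda)$ commute with all edges, and $T_{ij}=T_{ji}$.
\end{lemma}

\begin{proof}
Let $l \neq i,j$, and consider a cube of primitive configurations in the variables $y_i,z_j,z_l$. We identify configurations with the same $y$ by vertical edges. Let $A,A'$ be the two faces in the variables $(y_i,z_j)$, and let $G,G'$ be the two faces in the variables $(y_i,z_l)$. Then
\begin{equation}\label{cube}
G'A=A'G.
\end{equation}

Choose $y'_{ij}/y_{ij}$ of valuation $1$ and $z'_{ij}/z_{ij}$ with reduction $\lambda$. Then $A$ and $A'$ are the loops $T_{ij}(\lambda)$ at the two ends of the edge $z_l \to z'_l$. The faces $G$ and $G'$ are trivial in each of the following cases:
\begin{enumerate}
\item $v(y_{ij})>v(y_{jl})$;
\item $v(y_{ij})=v(y_{il})=v(y_{jl})$ and $z'_{il}/z_{il}$ is a unit.
\end{enumerate}
In these cases, $T_{ij}(\lambda)$ thus commutes with the edge $z_l \to z'_l$.

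Next, in case (2), choose instead $y'_{ij}/y_{ij}$ of valuation $-1$, and let $\mu$ be the reduction of $z'_{il}/z_{il}$. Then $A=T_{ij}(\lambda^{-1})$ and $G=T_{il}(\mu^{-1})$. By what we have just proved, $A'=A$ and $G'=G$. So \eqref{cube} says that $T_{ij}$ and $T_{il}$ commute at this configuration. Both commute with the edges changing $y_i$, so they commute with each other at every primitive configuration.

An arbitrary edge $z_l \to z'_l$ differs by a loop $T_{il}(*)$ from the path which moves $y_i$ into case (1), changes $z_l$ there, and moves $y_i$ back. Hence it commutes with $T_{ij}(\lambda)$. By symmetry, so do the edges changing $y_l$. The edges treated so far, together with translations, generate all edges.

Finally, consider a rectangle in the variables $(y_i,z_i)$. Up to a translation, changing $z_i$ amounts to changing all the other $z_l$. So the rectangle is $\prod_{l \neq i}T_{il}(\lambda_l)$, where $\lambda_l=\partial\{y'_{il}/y_{il},z'_{il}/z_{il}\}$. Symmetrically, it is $\prod_{l \neq i}T_{li}(\lambda_l)$. If its corners are much closer to the $j$-th point than to the others, then $\lambda_l=1$ for $l \neq j$, while $\lambda_j$ is arbitrary. Thus $T_{ij}=T_{ji}$.
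\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Conjugating by integral linear letters, we may assume that the base configuration is primitive modulo $\pi$. Add to each letter a term $s\varepsilon U$, with small general constants $\varepsilon \in E$, and close up the path with two small Lagrange letters over $\Lambda$. This is a homotopy to a loop of edges through integral configurations, and it does not change the products of the weights.

A loop of edges is a product of conjugates of rectangles, and each rectangle can be subdivided into rectangles in two variables. By Lemma \ref{central}, the loop is therefore $\prod_{i<j}T_{ij}(\lambda_{ij})$, where $\lambda_{ij}$ is the product of the symbols $\partial\{y_{ij},z'_{ij}/z_{ij}\}$ over its vertical edges.

At an integral configuration, $\partial\{y_{ij},z_{ij}\}=m/m'$, where $m$ and $m'$ are the reductions of $z_{ij}^{v(y_{ij})}$ and $y_{ij}^{v(z_{ij})}$. The change of $m$ along a vertical edge is its weight, and so is the change of $m'$ along a horizontal edge. Since the loop is closed, the total change of $m'$ along the vertical edges is inverse to its total change along the horizontal ones. So $\lambda_{ij}$ is the product of all the weights, which is $1$.
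\end{proof}

\section{From smooth isotopies to crossing changes}\label{appreal}

In this appendix, we prove the connectedness statement used in Lemma \ref{moving}. A \emph{crossing change} is the passage from a link $(x,y,z)$ with $(x,y)$ nodal to a link $(x,y,z')$, or the same operation on another coordinate. It is \emph{positive} if $\delta z'/\delta z>0$ at all real nodes, including the solitary ones. We write $\sim$ for the equivalence relation generated by shears and positive crossing changes.

\begin{theorem}\label{topology}
If $K$ and $L$ have the same real type, then $K \sim L$.
\end{theorem}

General shears make all three projections of a link nodal. If $k=\Qb$, we then replace the coordinates one at a time by those of a general triple, and the theorem follows. From now on $k=\Ra$.

\subsection{Continuous coefficients}

Let $x$ be finite and let $(e_i)$ be a basis of $B$ over $k[x]$. Let $\Cc_x$ be the space of sums $\sum b_i(x)e_i$, where each $b_i : \R \to \R$ is continuous and agrees with an element of $k(x)$ outside a compact set. For $b \in \Cc_x$, the section $\delta b$ is defined on $D_x(\R)$. A pair $(y,z) \in \Cc_x^2$ is \emph{admissible} if $\delta y$ and $\delta z$ have no common zero there. A \emph{step} is a straight segment of admissible pairs along which one member is constant.

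\begin{lemma}\label{continuous}
Suppose that two links with first coordinate $x$ are joined by a chain of steps and of compactly supported homotopies of admissible pairs. Then they are equivalent under $\sim$.
\end{lemma}

\begin{proof}
By subdivision, we may assume that there are only steps. By shears, we may assume that $(x,y)$ and $(x,z)$ are nodal at both ends. The Stone--Weierstrass theorem on $\mathbb{P}^1(\R)$ approximates each coefficient by an element of $k(x)$ without real poles, with error at most $\varepsilon(1+x^2)^{-N}$. Since the data are semialgebraic near infinity, all the segments remain admissible for $N$ large and $\varepsilon$ small.

Multiply the approximations by a common denominator $g(x)>0$ of large degree. Then add to each a small general element of a fixed finite-dimensional subspace of $B$ which surjects onto every subscheme of length $4$. The segments remain admissible for the same reason, and the original ends are joined to the new ones by steps. All the triples are now links, and all the projections involving $x$ are nodal. Each step has become a positive crossing change.
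\end{proof}

\subsection{Solitary nodes}

\begin{lemma}\label{solitary}
If a crossing change $(x,y,z) \to (x,y,z')$ preserves the signs at the real crossings, then $(x,y,z) \sim (x,y,z')$.
\end{lemma}

\begin{proof}
We may assume that the sign changes at a single solitary node $p=\{a,\bar a\}$, and we make a general linear change of $(x,y)$. The idea is to push the sign change to infinity along $D_x(\R)$.

\textbf{First step:} We arrange that a half-arc $J$ of $\{\im x=0\}$ runs from $a$ to infinity without meeting the real locus or a critical point of $x$. For the line, we also arrange that $x$ has even degree and that $J$ is asymptotically vertical.

On a circle, no non-real critical point of $x$ has a real value, since the plane curve has finitely many bitangents. If the arc through $a$ ended on the real locus in both directions, the harmonic function $\im x$ would vanish on the boundary of a compact region. Hence one half of it goes to infinity.

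On the line, let $\im a>0$, $u=-(t-\re a)^2$ and $u_0=u(a)$. Let $J_0$ be the ray which goes vertically upwards from $a$. The function $y$ is real at only finitely many points of $J_0$, since $x$ and $y$ are not both functions of $u$. Add $(c+c'y)x$ to $z$. A chord of $D_y$ on which $y$ is not real lies in $D_z$ for at most one real pair $(c,c')$. For general $(c,c')$, the set $\Sing(y,z)$ is therefore finite and misses $J_0$.

Let $P(u)=(u-u_0)g(u)u^N$, where $g$ vanishes to high order on $\Sing(y,z)$ and is positive on $[u_0,\infty)$. For large $N$, we have $P(u) \in k[y,z]$, $\deg P(u)>\deg x$, and $P'>0$ on $[u_0,\infty)$. Choose the sign in $x_r=x \pm rP(u)$ so that the two branches of $(x_r,y)$ at $p$ are transverse for all $r \geq 0$. For large general $r$, the chord $p$ is still a node. By the implicit function theorem, applied also at infinity, $x_r$ has an arc $J$ close to $J_0$.

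The passage from $(x,y,z)$ to $(x_r,y,z)$ is a shear. Choose $z^\flat \in \Cc_y$ such that $\delta z^\flat$ differs from $\delta z$ only on a very short arc of $D_y(\R)$ around $p$, and has the opposite sign at $p$. Let $(x_r,y,z'_r)$ be a link obtained from $(x_r,y,z)$ by changing the sign at $p$ alone. Then $(x,z') \to (x,z^\flat) \to (x_r,z^\flat) \to (x_r,z'_r)$ is a chain of steps. By Lemma \ref{continuous} for the coordinate $y$, we may replace $x$ by $x_r$.

\textbf{Second step:} There are real rational functions $b,b^*$ on $C$ such that, near infinity, $\delta b$ and $\delta b^*$ do not vanish on $D_x(\R)$ and have the same sign on every end except that of $J$.

Write $x=c\,\theta^d$ near the point at infinity of $J$, with $c$ real and $1/\theta$ a local parameter. On a circle, normalize $\theta$ so that it is positive on $J$, and prescribe the expansions $b=\theta+i$ and $b^*=\theta-i/\theta$ to high order. On each other circle, prescribe $b=b^*=\theta+i$ in the analogous parameter. On the line, take $\theta=t+O(1)$, so that $\theta$ is purely imaginary on $J$, and prescribe $b=\theta^2+\theta$ and $b^*=\theta^2+1/\theta$. The ends of $D_x(\R)$ are given by the non-real rays $\arg\theta \in (\pi/d)\mathbb{Z}$ and, for the line, by the real pairs $\{\theta,-\theta\}$. The signs on these ends are as required.

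\textbf{Third step:} After a shear, we may assume that $\delta z$ has finitely many zeros on $D_x$. Extend $J$ slightly beyond $a$. Since $x$ is unramified along $J$, elements of $\Cc_x$ can be modified on a compact part of $J \cup \bar J$ without affecting any other real chord. In particular, $(y,z')$ is joined by a step to a pair $(y,z^\flat)$ which differs from $(y,z)$ only near $p$. There, the vector $(\delta y,\delta z^\flat)$ makes one additional full turn around the origin.

Using cut-off functions of $|x|$, replace $y$ by $b$ far out. Further out, replace $z$ and $z^\flat$ by $b$. These are steps; denote the results by $(y_1,z_1)$ and $(y_1,z_1^\flat)$. Starting from $(y_1,z_1)$, make four more steps, each further out than the last, which change the pair near infinity as follows:
\[ (b,b) \to (b^*,b) \to (b^*,b^*) \to (b,b^*) \to (b,b). \]
The result $(y_2,z_2)$ differs from $(y_1,z_1)$ only on a compact set. Along $J$ it makes one additional full turn, and on the other ends no sign has changed. Exchanging the roles of the two members reverses the turn, so we can match the direction of the turn of $(y_1,z_1^\flat)$.

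The straight homotopy from $(y_2,z_2)$ to $(y_1,z_1^\flat)$ is admissible outside a compact part of $J$. On that part the two paths in $\R^2 \setminus \{0\}$ are homotopic with fixed ends, so the homotopy can be corrected there. We conclude by Lemma \ref{continuous}.
\end{proof}

\subsection{Proof of Theorem \ref{topology}}

Suppose first that $C$ is a union of circles. Subdivide a smooth isotopy from $K$ to $L$ finely, and approximate its intermediate stages in the $C^1$ topology by general triples in $B^3$. Pass from each stage to the next by replacing one coordinate at a time. All the triples which occur are links with nodal projections. The straight segments between them consist of embeddings of the real locus, so the signs at the real crossings are preserved. Lemma \ref{solitary} applies to each replacement.

Suppose now that $C$ is the line. By shears, we may assume that the first coordinates of $K$ and $L$ have odd degree and positive leading coefficient. For large $R$, both then satisfy the convex condition
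\[ x'(t)>0 \text{ for } |t| \geq R, \qquad x(-R)<x(t)<x(R) \text{ for } |t|<R. \]
They are long knots of the same type, so they are joined by a smooth isotopy through embeddings which satisfy this condition. We approximate its stages on $[-R-3,R+3]$ by polynomials. Adding $(t/(R+2))^{2N}$ to $x'$, with $N$ large, restores the condition on the tails and changes little on $[-R-1,R+1]$. The condition excludes real double points outside $[-R,R]$, so the argument given for circles applies. \qed

\end{document}
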